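\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Large primes and exotic spheres of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cokernel of $J$ is nonzero in every sufficiently large even stem. As a consequence, only finitely many spheres have a unique smooth structure. The classes in dimension $n$ are found in the Adams--Novikov spectral sequence at primes of size $n^{1/5}$.
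\end{abstract}
\maketitle

\section{Introduction}
Torsion at large primes is used here to produce exotic spheres of even dimension. The group $\Theta_n$ of homotopy $n$-spheres is related to the stable stems by the homomorphism
$$\Theta_n\longrightarrow \coker J_n$$
of Kervaire and Milnor \cite{KM}, which is onto at all odd primes. Our aim is the estimate
$$\#\{\,p \text{ prime} : p \text{ divides } |\Theta_n|\,\}\ \geq\ C\,\frac{n^{1/5}}{\log n}$$
for \emph{all} sufficiently large even $n$, with an absolute constant $C>0$. It implies that only finitely many spheres have a unique smooth structure.

The odd dimensions are understood. By the work of Kervaire--Milnor, Browder, Hill--Hopkins--Ravenel \cite{HHR} and Wang--Xu \cite{WX}, the smooth structure of an odd-dimensional sphere is unique only in dimensions $1,3,5,61$. Wang and Xu conjecture that $5,6,12,56,61$ are the only such dimensions above $4$. Behrens, Hill, Hopkins and Mahowald \cite{BHHM} verified this below $140$ and found exotic spheres in more than half of the even dimensions. Further $v_2$-periodic families were constructed in \cite{BBQ}, \cite{CD}. These methods work at the primes $2$ and $3$ and treat one residue class at a time. As far as we know, the finiteness of the set of exceptions has remained open.

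The first line of the Adams--Novikov spectral sequence which sees $\coker J$ is the 2-line. It was computed in \cite{MRW}, and Laures \cite{L} evaluated Toda brackets on it by means of the cobar complex and the $f$-invariant. At a prime $p$, however, it meets only the stems congruent to $-2$ modulo $2p-2$. To profit from large primes we allow the filtration to grow with $p$, keeping it too small to be hit by a differential. We construct nonzero classes in the stems $n$ with
\begin{equation}\label{stem}
\tfrac n2=R(p^2-1)+a(p^2-p-1)+c(p^3-p-1)+t(p^4-p)+d(p^4-p^3-1),
\end{equation}
where each of the five parameters runs through an interval of length proportional to $p$. A number of size $p^5$ has five digits, and the parameters move them independently. For a given $n$ the digits become equidistributed as $p$ varies, so many primes will do.

Several ingredients have a history. The spectra $V(1)$, $V(2)$ and their self maps are due to Smith and Toda \cite{S}, \cite{T2}. That classes of high filtration are divisible by large powers of $\beta_1$ is the principle behind Ravenel's infinite descent \cite[Ch.~7]{R}. The differential in Lemma \ref{toda} is a form of \cite[Lemma 5.1]{HW}. Lifting $p$-th powers with a derivation is Oka's method \cite{O}, and the reduction of $\beta_2$ modulo $(p,v_1)$ goes back to \cite{OS}. The exponential sum estimate is of a standard kind, compare \cite[Prop.~1.13]{MRSTT}.

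The paper begins with some cocycles and two May filtrations of the cobar complex. One filtration is used to compute the groups in which the first differentials land. It follows that the cocycles survive after multiplication by fixed powers of $v_2$ and $\beta_1$. With the other filtration we show that their products are nonzero in a quotient of the cobar complex. After a section on digits the main result is proved as Theorem \ref{main}. Some examples conclude the paper.

\section{The cobar complex}
Throughout, $p$ is a prime larger than some absolute constant, and $O(1)$ is independent of $p$. Put $q=2p-2$. An element of degree $qN$ has \emph{weight} $N$. We write
$$H^{s,N}(M)=\Ext^{s,qN}_{BP_*BP}(BP_*,M),\qquad A=BP_*/(p,v_1),\qquad A_i=A/(v_2^i),$$
and call $s$ the degree. The cobar differential is $dv=\eta_Rv-v$ on coefficients and $dx=x\otimes1+1\otimes x-\Delta x$ on $1$-cochains.

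For $0\le j<k$ let $t_{jk}=t_{k-j}^{p^j}$. It has weight $p^j+\dots+p^{k-1}$. The ideal $\mathfrak a=(p^2,pv_1,v_1^p,v_2^p)$ is invariant, and multiplication by $p$ embeds $A_p$ in $BP_*/\mathfrak a$. For $1\le j<k\le4$ we can therefore define $2$-cochains $b_{jk}$ over $A_p$ by
$$dt_{jk}=-\sum_{j<l<k}t_{jl}\otimes t_{lk}-p\,b_{jk}\mod\mathfrak a .$$
The classical name of $b_{jk}$ is $b_{k-j,j-1}$. Up to sign, $t_{01}$, $b_{12}$, $b_{23}$ are the reductions of $\alpha_1$, $\beta_1$, $\beta_{p/p}$. Over $A_p$ one has
\begin{equation}\label{formulas}
\begin{aligned}
&dv_2=0,\qquad dv_3=v_2t_{23},\qquad dv_4=v_3t_{34}+v_2t_{24}-v_3^pt_{01},\\
&dt_{03}=v_2b_{23}-\textstyle\sum_l t_{0l}\otimes t_{l3},\qquad
dt_{04}=v_2b_{24}+v_3b_{34}-\sum_l t_{0l}\otimes t_{l4},\\
&dt_{jk}=-\textstyle\sum_l t_{jl}\otimes t_{lk}\quad\text{for the other } j<k\le4,\\
&db_{jk}=\textstyle\sum_l(b_{jl}\otimes t_{lk}-t_{jl}\otimes b_{lk}).
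\end{aligned}
\end{equation}
The first three lines are \cite[4.3.1, 4.3.15]{R}. The last one is the identity $d^2t_{jk}=0$ modulo $\mathfrak a$, divided by $p$.

Let $\delta$ be the connecting homomorphism $H^*(A_{p-1})\to H^{*+1}(A)$ followed by reduction to $A_{p-1}$. It is a derivation.

\begin{lemma}\label{cocycles}
The cochains
$$u=v_3^p,\qquad \zeta=v_2t_{13}-t_{12}\,\eta_R(v_3),\qquad
\chi=\sum_{i=1}^{p-1}\tfrac1p\tbinom pi v_3^{p-i}v_2^{i-1}t_{23}^i$$
are cocycles over $A_{p-1}$. In cohomology $t_{01}\zeta=v_2^2b_{23}$ and $\delta\chi=b_{34}$.
\end{lemma}
\begin{proof}
The claims on $u$ and $\zeta$ follow from \eqref{formulas}, which also gives
$$d(v_2t_{03}-t_{02}\,\eta_Rv_3)=v_2^2b_{23}-t_{01}\otimes\zeta .$$
Over $A$ we have $\eta_Rv_3=v_3+v_2\theta$ with the primitive $\theta=t_{23}-v_2^{p-1}t_{01}$. Let $W(x,y)=((x+y)^p-x^p-y^p)/p$. Then $\chi$ lifts to $W(v_3,v_2\theta)/v_2$. By the cocycle identity for $W$ the coboundary of this lift is $v_2^{p-1}W(\theta\otimes1,1\otimes\theta)$. The second factor reduces to $b_{34}$.
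\end{proof}

We use the following version of the May spectral sequence, cf.\ \cite[\S3.2]{R}. Assign an integer $\mu(x)$ to each $v_i$ and $t_{jk}$. Extend $\mu$ additively to those monomials in which each $t_{jk}$ has exponent less than $p$ in each tensor factor. Suppose that $\mu(t_{j+1,k+1})<p\mu(t_{jk})$, and that every term of $dx$ has smaller value than $x$ for each generator $x$. Then $\mu$ defines a multiplicative increasing filtration of the cobar complex of $A_i$, $i\le p$. The associated graded is the cobar complex of a primitively generated truncated polynomial Hopf algebra with trivial coefficients. Hence
$$E_1=A_i\otimes\Lambda(h_{jk}:0\le j<k)\otimes\F_p[b_{jk}:1\le j<k].$$
Here $h_{jk}$ is the leading term of $t_{jk}$. The generator $b_{jk}$ is the leading term of the cochain of the same name, and $\mu(b_{jk})=p\mu(t_{j-1,k-1})$. If the coboundary of a cochain lowers the filtration by $r$, its leading term survives to $E_r$, and $d_r$ is given by the leading term of the coboundary. We call $r$ the \emph{drop} of the cochain.

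Every generator except $h_{01}$ has weight at least $p/2$ times its degree. Thus
\begin{equation}\label{line}
H^{s,N}(A_i)=0\qquad\text{for } N<p(s-1)/2 .
\end{equation}
We say that $h_{jk}$ and $b_{jk}$ \emph{cover} the places $j,\dots,k-1$, and that $v_k$ covers $0,\dots,k-1$. If $T_i$ factors of a monomial cover the place $i$, its weight is $\sum T_ip^i$.

Two filtrations will be needed:
$$\begin{array}{c|cccccccc}
 &t_{01}&t_{12}&t_{23}&t_{02}&t_{13}&t_{03}&v_2&v_3\\ \hline
\mu&0&-2&-2p-1&-1&-p-1&p+2&2p&2p\\
\mu'&1&1&1&4&5&p+1&0&2
\end{array}$$
The filtration $\mu$ is extended to the other generators by $\mu(t_{j+1,k+1})=p\mu(t_{jk})-1$ and by large values on the new $v_i$ and $t_i$. By \eqref{formulas} the differentials on generators are, up to sign,
\begin{align}
\mu:\quad& d_1h_{02}=h_{01}h_{12},\quad d_{p+1}b_{13}=b_{12}h_{23},\notag\\
&d_{p+2}h_{03}=v_2b_{23},\quad d_{p+2}h_{13}=h_{12}h_{23};\label{mu}\\
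\mu':\quad& d_1v_3=v_2h_{23},\quad d_1h_{03}=v_2b_{23},\quad d_2h_{02}=h_{01}h_{12}.\label{mu'}
\end{align}
The remaining generators which cover only the places $0,1,2$ have larger drops or are cocycles.

\begin{lemma}\label{omega}
There is a $2$-cocycle $\omega$ over $A_{p-1}$ with $\mu'$-leading term $v_2^4b_{13}$.
\end{lemma}
\begin{proof}
The element $v_2^4b_{13}$ survives to $E_3$, so it suffices to show that $E_3$ vanishes in degree $3$ and weight $p^2+5p+4$. A monomial in this bidegree has $(T_0,T_1,T_2)=(4,5,1)$ and is divisible by $v_2$. Hence $d_1$ cancels the monomials which involve $v_3$, $h_{23}$, $h_{03}$ or $b_{23}$. This leaves $v_2^3b_{13}h_{02}$ and $v_2^3h_{13}h_{01}h_{12}$. The first supports a $d_2$ and the second is hit by one.
\end{proof}

Let $\delta_1:H^s(A)\to H^{s+1}(BP_*/p)$ and $\delta_0:H^s(BP_*/p)\to H^{s+1}(BP_*)$ be the connecting homomorphisms, so that $\beta_i=\delta_0\delta_1v_2^i$. Let $\kappa\in H^{2,2p+1}(A)$ be the class of the cocycle
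$$(t_2-t_1^{p+1})\otimes t_1^p-t_1^p\otimes t_2 .$$
Its leading term is $2h_{02}h_{12}$ in both filtrations.

\begin{prop}\label{top}
Let $y\in H^*(A)$ satisfy $\kappa\beta_1^2y\ne0$. Then at least one of $\beta_1\,\delta_0\delta_1(v_2y)$ and $\beta_2\,\delta_0\delta_1(y)$ is nonzero in $H^*(BP_*)$.
\end{prop}
\begin{proof}
Let $Dy\in H^*(A)$ be the reduction of $\delta_0\delta_1y$. Lift $y$ to an integral cochain and write $dy=pX+v_1Y$. Then $dY=pZ$ and $dX+t_1\otimes Y=-v_1Z$, where $Z$ represents $Dy$. For $y=v_2$ one has $X\equiv t_2$ and $Y\equiv t_1^p$ modulo $(p,v_1)$. The Leibniz rule gives
$$D(v_2y)=v_2Dy+\beta_1y+[w],\qquad w=(t_2-t_1^{p+1})\otimes Y-t_1^p\otimes X.$$
In particular $\beta_2$ reduces to $2v_2\beta_1+\kappa$.

In weights below $p^2$ the $E_1$-term for the Hopf algebra $\F_p[t_1,t_2]$ is generated by $h_{01},h_{12},h_{02},b_{12}$. So its cohomology vanishes in the bidegrees $(3,3p+1)$, $(3,3p+2)$ and $(4,4p+2)$. Hence $\kappa^2=0$, and there are cochains $e,e'$ with
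$$de=\kappa\otimes t_1^p,\qquad de'=\kappa\otimes(t_2-t_1^{p+1})-e\otimes t_1 .$$
Then $\kappa\otimes w=d(e'\otimes Y-e\otimes X)$ over $A$, so $\kappa[w]=0$.

Suppose both classes in the statement vanish. Multiplying the reduction of the second by $\kappa$ gives $\kappa v_2\beta_1Dy=0$. The first then gives $0=\kappa\beta_1D(v_2y)=\kappa\beta_1^2y$.
\end{proof}

\section{The targets of the first differential}
From now on $m=\lfloor p/4\rfloor$. In this section we use the filtration $\mu$. The homology of $\Lambda(h_{01},h_{12},h_{02})$ under $d_1$ has the following basis:
$$\begin{array}{c|cccccc}
z&1&h_{01}&h_{12}&h_{01}h_{02}&h_{12}h_{02}&h_{01}h_{12}h_{02}\\ \hline
\lambda(z)&0&-3&1&-4&0&-3\\
\iota(z)&0&1&0&2&1&2
\end{array}$$
Here $\lambda(z)=2(T_1-T_0)-\deg z$ and $\iota(z)=T_0$. Each $z$ is the leading term of a cocycle. Indeed one can use $t_1$, $t_1^p$, $\kappa$, $t_1\kappa$ and $t_1\otimes(t_2-t_1^{p+1})-t_2\otimes t_1$.

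\begin{lemma}\label{small}
The group $H^{2p+1,\,p^2+5p+5}(A_m)$ is zero. Multiplication by $\alpha_1$ is injective on $H^{2p,\,p^2+2p+2}(A_m)$, and $v_2^2\beta_1^p$ is nonzero in this group.
\end{lemma}
\begin{proof}
Consider the weight $p^2+n_1p+n_0$ with $0\le n_i\le5$ and a degree $s=2p+O(1)$. Every monomial has $(T_0,T_1,T_2)=(n_0,p+n_1,0)$. So $E_2$ has as basis the monomials $v_2^rb_{12}^\alpha z$ with $\lambda(z)=2(p+n_1-n_0)-s$. All of them are permanent cycles, so $E_2=E_\infty$. For the first group one needs $\lambda(z)=-1$, which does not occur. The second has basis $v_2^2b_{12}^p$ and $v_2b_{12}^{p-1}h_{12}h_{02}$. Their products with $h_{01}$ are again basis elements.
\end{proof}

In weights below that of $v_4$ we can set $v_2$, $t_1^p$, $t_2$, $t_3$ equal to zero. This gives a filtered map of cobar complexes, and hence a map
$$\res:H^*(v_2^2A_m)\cong H^*(A_{m-2})\longrightarrow\F_p[v_3,b_{12}]\otimes\Lambda(h_{01}).$$
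Weights in $H^*(v_2^2A_m)$ include the factor $v_2^2$.

\begin{lemma}\label{large}
\begin{enumerate}
\item $H^{2p-1,\,p^3+p^2+p+1}(v_2^2A_m)=0$.
\item Every element of $H^{2p,\,p^3+p^2}(v_2^2A_m)$ is a multiple of $b_{23}$.
\item The map $\res$ is injective on $H^{2p-2,\,p^3}(v_2^2A_m)$.
\item $H^{2p+1,\,p^3+1}(A_m)$ is spanned by $\alpha_1b_{23}^p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the weight as $p^3+n_2p^2+n_1p+n_0$ and let $s$ be the degree. Consider a monomial of this weight and of degree $s+O(1)$. Let $r,e,\alpha,\beta,\gamma$ be the exponents of $v_2,v_3,b_{12},b_{23},b_{13}$. We have $T_0\equiv n_0$ modulo $p$ and $T_0<2p$. In (1)--(3) we also have $T_0\ge r\ge2$, so $T_0=p+n_0$.

Assume first that $T_0=p+n_0$. Then $e\ge p-m-O(1)$, so no factor covers the place $3$. Since $T_2\le p+1$ we get $\beta+\gamma\le m+O(1)$. The degree then forces $\alpha\ge p-m-O(1)$. It follows that
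$$(T_0,T_1,T_2)=(p+n_0,\ 2p+n_1-1,\ p+n_2-2).$$
The differentials \eqref{mu} preserve $T$. As $\alpha>0$ and $\gamma<p-1$, the differential $d_{p+1}$ cancels exactly the monomials which contain $b_{13}$ or $h_{23}$. So this part of $E_{p+2}$ has the basis
$$v_2^rv_3^e\,b_{12}^\alpha b_{23}^\beta\,h_{13}^{\epsilon}h_{03}^{\epsilon'}z .$$
Comparing $T_1-T_0$ with the degree, and $T_0$ with $T_2$, we find that in degree $s$
\begin{align}
\epsilon-\epsilon'-2\beta+\lambda(z)&=2(p-1+n_1-n_0)-s,\label{one}\\
r&=2+n_0-n_2+\beta+\epsilon-\iota(z).\label{two}
\end{align}
The right side of \eqref{one} is $-1,-2,0,-5$ in the four cases. In particular $\beta$ and $r$ are bounded. On this basis $d_{p+2}$ replaces $h_{03}$ by $v_2b_{23}$, because the terms with $h_{23}$ are already boundaries. Hence only monomials with $\epsilon'=0$ reach $E_{p+3}$. Moreover they have $\beta=0$, or else $r$ takes its least allowed value, which is $2$ in (1)--(3) and $0$ in (4).

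For (1) and (3), suppose $\beta\ge1$ and $r=2$. Then \eqref{two} says $\iota(z)=\beta+\epsilon$. By the table the left side of \eqref{one} is at most $-2$, which is impossible. So $\beta=0$. In (1) we would need $\epsilon+\lambda(z)=-1$, which does not occur. In (3) we need $\epsilon+\lambda(z)=0$ and $r\ge2$. This leaves only $v_2^2v_3^{p-2}b_{12}^{p-1}$, and this monomial is detected by $\res$.

For (2) consider the mapping cone of multiplication by $b_{23}$. Its $E_1$-term is $E_1/(b_{23})$, so its $E_{p+2}$-term consists of the above monomials with $\beta=0$. Now \eqref{one} forces $\epsilon=1$ and $\lambda(z)=-3$, and \eqref{two} gives $r\le1$. So the cone has no cohomology in this bidegree.

In (4) the equation $\epsilon+\lambda(z)=-5$ has no solution, and \eqref{two} gives $r>0$. It remains to treat the monomials with $T_0=1$. No factor covers the place $3$, for otherwise the degree would be too small. So $(T_1,T_2)$ is $(0,p)$ or $(p,p-1)$. The first case gives $h_{01}b_{23}^p$. In the second, $\gamma\le p-1$, with strict inequality if $h_{23}$ is present. Hence a monomial which survives $d_{p+1}$ is of one of two kinds. Either $\gamma=0$ and $h_{23}$ is absent. Then $\alpha,\beta\ge p-O(1)$ and the degree is too large. Or $h_{23}$ is present and $\alpha=0$. Then $\beta+\gamma\le p-2$ and there are at most four exterior factors, so the degree is at most $2p$.
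\end{proof}

\section{Permanent cycles}
The spectrum $V(1)$ with $BP_*V(1)=A$ has a self map inducing $v_2$ \cite{S}. Let $K_i$ be the cofibre of its $i$-th power, so that $BP_*K_i=A_i$. The class $v_3$ is a permanent cycle for $K_1=V(2)$ \cite{T2}. We also use Toda's differential \cite{T1}, \cite[4.4.22]{R}: up to a unit,
\begin{equation}\label{todadiff}
d_{2p-1}\beta_{p/p}=\alpha_1\beta_1^p .
\end{equation}
In this section $d_r$ denotes Adams--Novikov differentials.

It is convenient to work with $BP$-synthetic spectra \cite{P}, \cite[\S9]{BHS}. The functor $\nu$ preserves cofibre sequences which are short exact in $BP$-homology. So $\nu K_i$ is a finite complex with eight cells. Reduction modulo $\tau$ is a symmetric monoidal functor to the stable category of comodules and takes $\nu K_i$ to $A_i$. Let $\pi^{s,N}Z$ be the homotopy of $Z$ in stem $qN-s$ and filtration $s$, and let $H^{s,N}(Z)=\pi^{s,N}(Z/\tau)$. For the finite complexes used below sparseness gives an exact sequence
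$$\pi^{s+q,N+1}Z\xrightarrow{\tau^q}\pi^{s,N}Z\to H^{s,N}(Z)\xrightarrow{\partial}\pi^{s+q+1,N+1}Z\xrightarrow{\tau^q}\pi^{s+1,N}Z .$$
For $Z=\nu K_i$ a class $x$ is a permanent cycle if and only if $\partial x=0$, and $\partial x$ reduces to $\pm d_{2p-1}x$. By $\tau$-completeness, $\pi^{s,N}Z=0$ if $H^{s+iq,N+i}(Z)=0$ for all $i\ge0$.

\begin{lemma}\label{ring}
There is a map $\nu K_m\wedge\nu K_m\to\nu K_m$ which reduces to the product of $A_m$. The object $\nu K_1$ is a homotopy commutative and associative ring, and the boundary map $\delta'$ of the cofibre sequence $\Sigma^{|v_2|}\nu K_1\to\nu K_2\to\nu K_1$ is a derivation.
\end{lemma}
\begin{proof}
Let $Y$ be a finite complex whose cells have bidegrees $(s,N)$ with $|s|\le12$ and $N\le3p^2/4$. By \eqref{line} the groups $\pi^{s',N+1}\nu K_i$ vanish for $s'\ge q-12$. Hence $[Y,\nu K_i]\to[Y,\nu K_i/\tau]$ is bijective. All maps and relations in the statement hold modulo $\tau$, and their sources are complexes of this kind.
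\end{proof}

In particular, products of permanent cycles for $K_m$ are permanent cycles.

\begin{lemma}\label{toda}
In the homotopy of $\nu K_m$ one has $\tau^qv_2^2\beta_1^p=0$.
\end{lemma}
\begin{proof}
Apply \eqref{todadiff} to the relation $t_{01}\zeta=v_2^2b_{23}$. Up to a unit this gives $\alpha_1d_{2p-1}\zeta=\alpha_1v_2^2\beta_1^p$. By Lemma \ref{small}, $d_{2p-1}\zeta$ is a unit multiple of $v_2^2\beta_1^p$. The same then holds for $\partial\zeta$, since $\pi^{2p+q,\,p^2+2p+3}\nu K_m=0$ by \eqref{line}. Finally $\tau^q\partial\zeta=0$.
\end{proof}

\begin{lemma}\label{first}
The classes $u$, $\chi$ and $v_2^2b_{34}$ in $H^*(A_m)$ are $d_{2p-1}$-cycles.
\end{lemma}
\begin{proof}
By Lemma \ref{large}(4), $d_{2p-1}b_{34}$ is a multiple of $\alpha_1b_{23}^p$. This class is killed by $v_2^2$, because $v_2^2b_{23}$ is divisible by $\alpha_1$.

In the homotopy of $\nu K_1$ we have $p=0$, $\delta'\delta'v_3=0$ and $(\delta'v_3)^2=0$. Hence $\delta'$ kills $v_3^p$ and $v_3^{p-1}\delta'v_3$, and both lift to $\nu K_2$. The lifts are detected by $u$ and $\pm\chi$, because
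$$H^{0,\,p^3+p^2-1}(A_1)=0=H^{1,\,p^3+p^2-p-2}(A_1).$$
To see this vanishing, reduce the weights modulo $p^2+p+1$. They become $p^2$ and $2p^2$, whereas $v_3$ has weight $0$ and each $h_{jk}$ has weight $0$ or $\pm p^i$.

So for $x=u$ or $\chi$ the element $\partial x$ vanishes in $\nu K_2$ and comes from the fibre of $\nu K_m\to\nu K_2$. Therefore $d_{2p-1}x$ is the image of a permanent cycle $o\in H^*(v_2^2A_m)$. For $x=u$ we have $o=0$ by Lemma \ref{large}(1). For $x=\chi$ we can write $o=\beta_{p/p}o'$ by Lemma \ref{large}(2). The Leibniz rule gives
$$0=d_{2p-1}o=d_{2p-1}(\beta_{p/p})\,o'\pm\beta_{p/p}\,d_{2p-1}o' .$$
Apply $\res$, which kills $b_{23}$. By \eqref{todadiff} we get $h_{01}b_{12}^p\res(o')=0$. The class $o'$ has even degree, so $\res(o')=0$. Now $o'=0$ by Lemma \ref{large}(3).
\end{proof}

\begin{prop}\label{permanent}
The classes
$$v_2,\qquad\beta_1,\qquad\omega,\qquad v_2^2\beta_1^4u,\qquad v_2^2\beta_1^4\chi,\qquad v_2^4\beta_1^4b_{34}$$
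are permanent cycles for $K_m$.
\end{prop}
\begin{proof}
The first two are known, and for $\omega$ we use Lemma \ref{small} and \eqref{line}. Let $x\in H^{s,N}(A_m)$ be one of the classes of Lemma \ref{first}. Then $N\le p^3+p^2+p$, and $\partial x=\tau^qx_1$ with $x_1\in\pi^{s+2q+1,N+2}\nu K_m$.

Let $L$ be the synthetic cofibre of $\beta_1^{p-4}$ on $\nu K_m$. The May $E_1$-term for $H^*(L)$ is $E_1/(b_{12}^{p-4})$. In a monomial of this quotient the factors $h_{01},h_{12},h_{02},b_{12}$ contribute at most $2p-7$ to the degree. Every other $h_{jk}$ or $b_{jk}$ has weight at least $p^2$. So a monomial of degree at least $iq+1$ has weight at least $p^2(i(p-1)-p+4)$. For $i\ge2$ this exceeds $N+i$. Hence $\pi^{s+2q+1,N+2}L=0$ and $x_1=\beta_1^{p-4}x_2$ for some $x_2$. By Lemma \ref{toda},
\[\partial(v_2^2\beta_1^4x)=\tau^qv_2^2\beta_1^p\,x_2=0 .\qedhere\]
\end{proof}

\section{The reduction to a quotient}
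\begin{definition}
Put $\varepsilon=10^{-4}$. A tuple of integers $(R,a,c,d,t)$ is \emph{admissible} for $p$ if each entry differs by at most $\varepsilon p/10$ from the corresponding entry of
$$(7/8,\ 30\varepsilon,\ \varepsilon,\ 2\varepsilon,\ 3\varepsilon)\cdot p .$$
\end{definition}

\begin{prop}\label{nonzero}
For an admissible tuple the product
$$\kappa\,\chi\,v_2^{R-4c}\,b_{12}^a\,\omega^c\,u^t\,b_{34}^d$$
is nonzero in $H^*(A_{p-1})$.
\end{prop}
\begin{proof}
The weight $N$ of the product is less than $6\varepsilon p^4$. In this range the cobar complex involves only $v_i$ and $t_i$ with $i\le4$. By \eqref{formulas} we may pass to the quotient in which $t_{34}=t_{24}=t_{14}=0$. We filter it by $\mu'$, with $\mu'(v_4)=2p+2$ and $\mu'(t_{04})=5p+1$. In our range $E_1$ is generated by $v_2,v_3,v_4$, by $h_{01},h_{12},h_{23},h_{02},h_{13},h_{03},h_{04}$, and by the $b_{jk}$ with $k\le4$. Up to sign, the nonzero values of $d_1$ on generators are
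\begin{equation}\label{koszul}
v_3\mapsto v_2h_{23},\qquad v_4\mapsto v_3^ph_{01},\qquad h_{03}\mapsto v_2b_{23},\qquad h_{04}\mapsto v_2b_{24}.
\end{equation}
The leading term of the product is a unit multiple of
$$\Xi=h_{12}h_{02}\,(v_3^{p-1}h_{23})\,v_2^R\,u^t\,b_{12}^ab_{13}^cb_{34}^d .$$
Let $F$ be its degree. We have to show that $\Xi$ is not hit.

\emph{The monomials.} Consider a monomial of weight $N$ and degree $F+O(1)$. Let $r,e,g$ be the exponents of $v_2,v_3,v_4$, and let $n_{jk}$ be that of $b_{jk}$. Then $g$ and $e/p$ are at most $6\varepsilon p$, and $\sum n_{jk}\le34\varepsilon p$. Write $v_3^e=v_3^{e_0}u^{e_1}$, and let $u$ cover the places $1,2,3$. Since $N\equiv R$ modulo $p$, we can choose the integers $e_0,e_1$ so that $T_0=R$. Then $-p/7<e_0<0.88p$, as $0\le r<p$.

The number $T_1-T_0$ is $e_1+n_{12}+n_{13}+n_{14}+O(1)$. So $T_1$ differs by less than $p$ from its value for $\Xi$. The two values are congruent modulo $p$, hence equal. The same argument applies to $T_2$, and then $T_3$ agrees as well. Together with the degree this gives, up to $O(1)$,
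\begin{align*}
e_1+n_{12}+n_{13}+n_{14}&=t+a+c,\\
e_0+e_1+g+n_{23}+n_{13}+n_{24}+n_{14}&=t+c,\\
e_1+g+n_{34}+n_{24}+n_{14}&=t+d,\\
\textstyle\sum n_{jk}&=a+c+d .
\end{align*}
The second equation bounds $e_0$, and hence $|r-R|\le60\varepsilon p$. The other three give $2e_1+g+n_{14}-n_{23}=2t+O(1)$, and with the third it follows that $e_1\ge t-d-O(1)$. Thus the exponent of $v_2$ is far from $0$ and from $p-1$. The exponent of $v_3$ is far larger than $p$, and that of $v_4$ is less than $p-1$.

\emph{The $E_2$-term.} In these bidegrees we may therefore compute the homology of \eqref{koszul} as if $v_2$ and $v_3$ were invertible. The last three differentials cancel the pairs $(v_4,h_{01})$, $(h_{03},b_{23})$, $(h_{04},b_{24})$. The first leaves $u^{e_1}$ and $u^{e_1}v_3^{p-1}h_{23}$. So $E_2$ has a basis consisting of monomials in
$$v_2,\quad u,\quad b_{12},\quad b_{13},\quad b_{34},\quad b_{14},\quad h_{12},\quad h_{02},\quad h_{13},\quad v_3^{p-1}h_{23},$$
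and $\Xi$ is one of them. For these monomials the second and third equations give $n_{34}-n_{13}=d-c+O(1)$. In particular $n_{34}>0$.

\emph{The higher differentials.} In the quotient define
$$\xi=u\,t_{02}-v_4t_{12},\qquad \psi=v_2b_{14}-t_{12}\otimes t_{04}.$$
The formulas \eqref{formulas} give
$$d\xi=0,\qquad d\psi=-\zeta\otimes b_{34}.$$
The leading terms of $\omega,\xi,\zeta,\chi,\psi$ are
$$v_2^4b_{13},\qquad uh_{02},\qquad v_2h_{13},\qquad v_3^{p-1}h_{23},\qquad v_2b_{14}.$$
The exponents of $v_2$ and $u$ are large. So each basis monomial of $E_2$ is the leading term of a product of these five cochains and of $v_2,u,b_{12},b_{34},t_{12}$. All factors except $\psi$ are cocycles, and $\psi$ has drop $\rho=p^2-5$. Hence the next differential is $d_\rho$, the derivation with $d_\rho b_{14}=\pm h_{13}b_{34}$. Its image consists of multiples of $h_{13}$ and does not contain $\Xi$.

Since $n_{34}>0$ and $n_{14}<p-1$, this differential cancels all monomials which contain $b_{14}$ or $h_{13}$. The remaining ones are leading terms of cocycles. So no later differential starts in degree $F-1$ and weight $N$, and $\Xi$ survives.
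\end{proof}

\begin{prop}\label{classes}
Let $(R,a,c,d,t)$ be admissible for $p$, and define $n$ by \eqref{stem}. Then $\pi_n^{S}$ contains an element of order $p$.
\end{prop}
\begin{proof}
Put $j=R-4c-(p-1-m)$, which is close to $p/8$, and
$$x=\chi\,v_2^j\,b_{12}^{a-2}\,\omega^c\,u^t\,b_{34}^{d-1}\in H^*(A_{p-1}).$$
We have $j\ge2t+4d$ and $a-2\ge4(t+d)$. So by Proposition \ref{permanent} the reduction of $x$ to $A_m$ is a permanent cycle for $K_m$. Let $y\in H^*(A)$ be its image under the connecting homomorphism. Then $y$ and $v_2y$ are permanent cycles for $V(1)$. Hence $\beta_1\delta_0\delta_1(v_2y)$ and $\beta_2\delta_0\delta_1(y)$ are permanent cycles for the sphere. Both have filtration $2(a+c+d)$ and weight
$$R(p+1)+ap+c(p^2+p)+t(p^3+p^2+p)+dp^3,$$
so they lie in stem $n$.

The reduction of $y$ to $A_{p-1}$ is $v_2^{p-1-m}\delta x$. Since $\delta$ is a derivation, $\delta\chi=b_{34}$ and $\chi^2=0$, we obtain
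$$\chi\,\kappa\beta_1^2y=\pm\kappa\,\chi\,v_2^{R-4c}\,b_{12}^a\,\omega^c\,u^t\,b_{34}^d .$$
This is nonzero by Proposition \ref{nonzero}. By Proposition \ref{top} one of the two permanent cycles is nonzero in the $E_2$-term. Its filtration is less than $2p-1$, so no differential hits it.
\end{proof}

\section{Digits at varying primes}
\begin{lemma}\label{primes}
Let $U\subset(\R/\Z)^4$ be open and nonempty, and let $0<c_1<c_2\le2c_1$. For all sufficiently large $M$ there are $\gg M^{1/5}/\log M$ primes $p\in[c_1M^{1/5},c_2M^{1/5}]$ with
$$\Bigl(\frac M{2p},\frac M{2p^2},\frac M{2p^3},\frac M{2p^4}\Bigr)\in U .$$
\end{lemma}
\begin{proof}
Put $P=c_1M^{1/5}$ and $e(x)=e^{2\pi ix}$. Fix integers $k_1,\dots,k_4$, not all zero, and let $f(x)=\sum k_iM/(2x^i)$. By Weyl's criterion, the prime number theorem and partial summation, it is enough to show that $\sum\Lambda(l)e(f(l))=o(P)$ on subintervals of $[P,2P]$. Here $\Lambda$ is the von Mangoldt function. The first nonzero term of $f$ dominates in each derivative. It has size $G_0=P^{5-i}\in[P,P^4]$.

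Van der Corput's test \cite[Thms.~5.9, 5.11, 5.13]{Ti} says the following. If $|g^{(k)}|\asymp\lambda$ on an interval of length at most $L$, and $K=2^{k-1}\ge2$, then
$$\textstyle\sum e(g(l))\ll L\lambda^{1/(2K-2)}+L^{1-2/K}\lambda^{-1/(2K-2)}.$$
Suppose that $|g^{(k)}|\asymp L^{\theta-k}$ for $2\le k\le14$, where $1/3\le\theta\le13$. The choice $k=\lceil\theta\rceil+1$ bounds the sum by $L^{1-\eta}$, with an absolute $\eta>0$.

Now apply Vaughan's identity \cite[\S13.4]{IK} with both parameters equal to $P^{1/3}$. Up to factors $P^{o(1)}$ there are two kinds of sums. The first are the sums $\sum_le(f(dl))$ with $d\le P^{2/3}$ and $l\asymp L=P/d$. The estimate above applies with $L^\theta=G_0$ and saves a power of $P$.

The second are bilinear sums over $d\asymp D$ and $l\asymp L$, with $DL\asymp P$ and $P^{1/3}\ll D,L\ll P^{2/3}$. Cauchy's inequality bounds the square of such a sum by
$$P^{o(1)}L\sum_{d,d'}\Bigl|\sum_l e\bigl(f(dl)-f(d'l)\bigr)\Bigr| .$$
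For $d\ne d'$ the estimate applies with $L^\theta=G_0|d-d'|/D$, because $L^{1/2}\ll G_0|d-d'|/D\ll L^{12}$. The total is at most $P^{o(1)}(DL^2+D^2L^{2-\eta})$, which again saves a power of $P$.
\end{proof}

\begin{prop}\label{digits}
For every sufficiently large even $n$ there are $\gg n^{1/5}/\log n$ primes $p\asymp n^{1/5}$ for which \eqref{stem} has an admissible solution.
\end{prop}
\begin{proof}
Put $M=n/2$. Equation \eqref{stem} reads $M=\sum_{i=0}^4x_ip^i$ with
$$x_0=-(R+a+c+d),\quad x_1=-(a+c+t),\quad x_2=R+a,\quad x_3=c-d,\quad x_4=t+d .$$
Conversely,
$$c=\tfrac12(x_3-x_0-x_2),\quad d=c-x_3,\quad t=x_4-d,\quad a=-x_1-c-t,\quad R=x_2-a .$$
Let
$$(\xi_0,\dots,\xi_4)=(-\tfrac78-33\varepsilon,\ -34\varepsilon,\ \tfrac78+30\varepsilon,\ -\varepsilon,\ 5\varepsilon),\qquad\eta=\varepsilon/1000 .$$
Integers $x_i$ with $|x_i-\xi_ip|\le\eta p$ and $x_0+x_2+x_3$ even thus define an admissible tuple.

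By Lemma \ref{primes} there are $\gg M^{1/5}/\log M$ primes with $|M/p^5-\xi_4|<\eta/2$ for which there exist integers $F_1\equiv M$ and $F_2\equiv F_3\equiv F_4\equiv0$ modulo $2$ with
$$|M/p^i-\xi_{i-1}-F_i|<\eta/2\qquad(1\le i\le4).$$
Set $F_0=M$, $x_i=F_i-pF_{i+1}$ for $i\le3$, and $x_4=F_4$. Then $\sum x_ip^i=M$ and $|x_i-\xi_ip|\le\eta p/2+O(1)$. Finally $x_0+x_2+x_3\equiv M-F_1\equiv0$ modulo $2$.
\end{proof}

\section{The cokernel of $J$ in even dimensions}
\begin{thm}\label{main}
There are constants $C>0$ and $n_0$ with the following property. For every even $n\ge n_0$ at least $Cn^{1/5}/\log n$ odd primes divide the order of $\coker J_n$, and each of them divides the order of $\Theta_n$.
\end{thm}
\begin{proof}
By Propositions \ref{digits} and \ref{classes}, the stem $\pi^S_n$ has $p$-torsion for that many primes. At an odd prime the image of $J$ is zero in positive even dimensions. The cokernel of $\Theta_n\to\coker J_n$ has order at most two \cite{KM}.
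\end{proof}

\begin{cor}
The sphere $S^n$ has an exotic smooth structure for all but finitely many $n$.
\end{cor}
\begin{proof}
For large even $n$ the group $\Theta_n$ is nonzero by the theorem. For odd $n>61$ it is nonzero by \cite{KM} and \cite{HHR}, see \cite{WX}. For $n\ge5$ a nonzero element of $\Theta_n$ is a manifold which is homeomorphic but not diffeomorphic to $S^n$.
\end{proof}

We have not computed $n_0$, and the method would give a very large value. So the theorem proves that the list of exceptions is finite, but it does not prove the precise list conjectured in \cite{WX}.

\section{Examples}
At a fixed prime, the elements $\beta_i$ occupy one even stem in every $p^2-1$. In contrast, distinct admissible tuples give distinct stems in \eqref{stem}, because each $x_i$ varies in an interval shorter than $p$. There are $\gg p^5$ such tuples. Hence the proportion of even $n<p^5$ for which $\pi_n^S$ has $p$-torsion is bounded below by a positive constant, for all sufficiently large $p$.

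The simplest classes obtained from Proposition \ref{permanent} are Greek letter elements. Applying the three connecting homomorphisms to $v_2^{m-j}\beta_1^4u$ shows that $\beta_1^4\gamma_{p/j}$ is a permanent cycle for $1\le j\le m-2$. These classes lie in odd stems. It is the odd factor $\chi$ which moves the family of Proposition \ref{classes} to the even ones.

Finally, the primes in Theorem \ref{main} are of size $n^{1/5}$. Their product gives
$$\log|\Theta_n|\ \geq\ \log|\coker J_n|-\log2\ \gg\ n^{1/5}$$
in every sufficiently large even dimension.

\end{document}
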